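\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\tors}{\mathrm{tors}}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title[Universal norms and metabelian sections]{Universal norms and metabelian sections\\ for $p$-adic curves}
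\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a curve $X$ of genus at least two over a $p$-adic field, we determine the $p$-primary Brauer group and the universal norms in the tower of covers obtained from multiplication by $p^n$ on its Jacobian. Both are accounted for by finitely many torsion points, whatever the prime $p$ and the reduction of $X$. We use this to classify the de Rham sections of the geometrically metabelian pro-$p$ fundamental group: they are the $\ZZ_p$-linear zero-cycles of degree one supported on a prime-to-$p$ torsion packet. A metabelian section comes from a rational point exactly when it lifts to a de Rham section of the three-step solvable quotient. Examples show that two steps do not suffice to detect a rational point.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

Let $X$ be a nice (smooth, projective, geometrically integral) curve of genus at least two over a finite extension $F$ of $\QQ_p$. Every point of $X(F)$ gives a conjugacy class of sections of $\pi_1(X) \to G_F$, and the $p$-adic section conjecture asserts that every section arises in this way. A proof has recently been given in \cite{OpenAI}, following work of Koenigsmann \cite{Koenigsmann} on the birational version and of Pop and Stix \cite{PS} on valuations.

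One would like to know how little of the fundamental group is needed to recognize a point. In the birational setting, Pop \cite{Pop} showed that a metabelian pro-$p$ quotient is enough when $\mu_p \subset F$. For $\pi_1(X)$ the situation is different: Hoshi \cite{Hoshi} found that even the full geometrically pro-$p$ quotient can have sections that come from no point. Some condition must therefore be imposed. The natural one from the point of view of $p$-adic Hodge theory is that the section be de Rham, in the sense that the extensions it defines of $\QQ_p$ by Tate modules of covers of $X$ are de Rham (Definition \ref{def:de-rham}).

In this paper, we solve the resulting problem for the metabelian pro-$p$ quotient, and find the least solvable length at which de Rham sections detect points. Call two points of $X(\bar F)$ equivalent if their difference is torsion of order prime to $p$ in $J = \Jac(X)$, and call the equivalence classes \emph{$p'$-packets}. They are finite by Raynaud's theorem \cite{Raynaud}. We prove that
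\begin{enumerate}
  \item the de Rham sections of the geometrically metabelian pro-$p$ fundamental group, up to conjugacy, correspond bijectively to the $\ZZ_p$-linear zero-cycles of degree one on $X$ supported on a single $p'$-packet (Theorem \ref{thm:metabelian}); and
  \item the metabelian sections that lift to de Rham sections of the geometrically three-step solvable pro-$p$ quotient correspond bijectively to $X(F)$ (Theorem \ref{thm:three-step}).
\end{enumerate}
A curve without rational points can carry cycles as in (1), so three cannot be replaced by two. We make no assertion about sections that are not de Rham, and we do not use \cite{OpenAI}.

Both statements come from a computation of universal norms. Map $X$ to $J$, let $X_n$ be the pullback of $[p^n]\colon J \to J$, and let $J_n = \Jac(X_n)$. Roughly speaking, a de Rham metabelian section is a compatible sequence of divisor classes of degree one on such a tower. For a fixed abelian variety in a tower of fields, universal norms have been studied since Mazur \cite{Mazur}; over deeply ramified extensions, Coates and Greenberg \cite{CG} showed that their size is governed by the reduction type, and in the ordinary case they are abundant. Here the field is fixed and the abelian variety grows. We find that, although $\dim J_n$ grows exponentially, the inverse limit of the $p$-adic completions of the groups $J_n(F)$ always has finite rank, and we give generators for it.

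Several ingredients are taken from earlier work. The passage from a Brauer class to a valuation follows \cite{Pop, PS}. Mochizuki \cite{Mochizuki} proved that a point is determined by its full pro-$p$ section; he also used Hodge theory and points of degree prime to $p$ on covers to recognize geometric sections, over base fields with imperfect residue field. Abelian sections are related to zero-cycles in \cite{EW}, and sections satisfying a condition on the line bundles of all covers are studied in \cite{Saidi}. That the tower becomes perfectoid over $\CC_p$ follows from \cite{covers}, and He \cite{He} gives a criterion for perfectoidness in Galois towers by way of Sen theory. Our tower is defined over $F$ itself and is not Galois. The main point is that it is nonetheless perfectoid at every point that does not come from $\CC_p$, because the tangent direction of $X$ in $J$ is not constant.

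In section \ref{section:perfectoid}, we prove this using Fontaine's integration of differentials. In section \ref{section:brauer}, we deduce the structure of the Brauer group and of the universal norms. In section \ref{section:sections}, we translate de Rham sections into divisor classes, and in section \ref{section:results} we prove (1) and (2). Finally, section \ref{section:examples} contains examples.

\section{Perfectoid points of abelian towers}
\label{section:perfectoid}

In this section and the next, we allow a slightly more general tower. Let $A$ be an abelian variety over $F$ of dimension $d \geq 2$, and let $\iota\colon X \to A$ be a morphism such that $\pi_1(X_{\bar F}) \to T_pA$ is surjective. Then the pullback $X_n \to X$ of $[p^n]\colon A \to A$ is a nice curve, and $\iota^*$ is injective on $H^0(A_{\bar F}, \Omega^1)$. Let
\[
X_\infty = \varprojlim X_n, \qquad K_n = F(X_n), \qquad K = \bigcup_n K_n.
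\]
The projections $a_n\colon X_n \to A$, viewed as points of $A(K_n)$, satisfy $a_0 = \iota$ and $pa_{n+1} = a_n$.

Fix an absolute value on $\bar K$ extending that of $F$. Let $\OO, \bar\OO, R, \bar R$ be the valuation rings of $F, \bar F, K, \bar K$. The closure of $\bar F$ in the completion of $\bar K$ is $\CC_p$. We say that the absolute value is \emph{nonclassical} if $\bar K \not\subset \CC_p$. Since $\CC_p$ is algebraically closed and $\bar K/\bar F$ has transcendence degree one, this is equivalent to $\bar K \cap \CC_p = \bar F$.

We first recall a construction of Fontaine \cite[\S4]{Fontaine}. Choose a proper flat model $\mathcal A$ of $A$ over $\OO$, and a proper flat model of $A \times A$ on which the projections and the addition map $\mu$ extend to morphisms to $\mathcal A$. For $\omega \in H^0(\mathcal A, \Omega^1_{\mathcal A/\OO})$, the form $\mu^*\omega - \mathrm{pr}_1^*\omega - \mathrm{pr}_2^*\omega$ is torsion, so it is killed by a power $p^r$ independent of $\omega$. Put $W = p^rH^0(\mathcal A, \Omega^1_{\mathcal A/\OO})$, with $r$ large enough that $W$ is a lattice in $H^0(A, \Omega^1)$. Since $A(\bar K) = \mathcal A(\bar R)$, we obtain a biadditive pairing
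\[
A(\bar K) \times W \to \Omega := \Omega^1_{\bar R/\OO}, \qquad \langle a, \omega \rangle = a^*\omega.
\]
For $a \in A(\bar F)$ it factors through $\Omega^1_{\bar\OO/\OO}$, which is isomorphic to $\bar F/\bar\OO$ as an $\bar\OO$-module. Fix such an isomorphism. Each $u = (u_n) \in T_pA$ then has \emph{periods}
\[
c_\omega(u) = (\langle u_n, \omega\rangle)_n \in T_p(\bar F/\bar\OO) = \OO_{\CC_p}.
\]
Fontaine proves that $V_p(\Omega^1_{\bar\OO/\OO}) \cong \CC_p(1)$, that $\omega \mapsto c_\omega$ identifies $H^0(A, \Omega^1)$ with $\Hom_{G_F}(V_pA, \CC_p(1))$, and that $V_pA \otimes \CC_p \cong \CC_p^d \oplus \CC_p(1)^d$.

Let $F'/F$ be a finite extension over which $A$ has split semistable reduction, and let $A^+ \subset A(\bar F)$ be the group of points of the formal group of the N\'eron model over $F'$. The kernel of the period map is studied in \cite{IMZ}; we need only the following.

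\begin{lemma}
\label{lem:period}
If $u \in T_pA$ is nonzero and $u_n \in A^+$ for all $n$, then $c_\omega(u) \neq 0$ for some $\omega \in W$.
\end{lemma}
\begin{proof}
Let $V_0 \subset V_pA$ be the common kernel of the $c_\omega$. It is $G_F$-stable, and $V_0 \otimes \CC_p$ lies in the summand $\CC_p^d$. So $V_0$ is Hodge--Tate with all weights zero, and by Sen's theorem \cite{Sen}, inertia acts on it through a finite quotient. If $u \in V_0$, all the $u_n$ are therefore defined over one discretely valued field. Over such a field, a fixed power of $p$ maps the formal group into the region where the logarithm is injective. Thus the $u_n$ have bounded order, which forces $u = 0$.
\end{proof}

\begin{lemma}
\label{lem:inertia}
Suppose the absolute value is nonclassical. There is an isometric automorphism $\gamma$ of $\bar K$ over $K_0\bar F$ such that the points $u_n = \gamma a_n - a_n$ lie in $A^+$ and are not all zero.
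\end{lemma}
\begin{proof}
Let $E_n = K_n\bar F$, with valuation ring $R_n$. The Galois group of $\bigcup_n E_n$ over $E_0$ is identified with $T_pA$ by $\gamma \mapsto (\gamma a_n - a_n)_n$. We first show that its inertia subgroup is nontrivial.

Choose $t \in E_0 \setminus \bar F$. Then $\rho = \inf_{c \in \bar F}|t - c|$ is positive, and factoring $f \in \bar F(t)$ into linear factors gives $|df/dt| \leq |f|/\rho$. So $d/dt$ extends continuously to the completion of $\bar F(t)$, and its unique extension to any finite extension of that complete field is again continuous. Hence the image of $\Omega^1_{R_0/\bar\OO}$ in $E_0\,dt$ is bounded. If inertia were trivial, each $R_n$ would be ind-\'etale over $R_0$, so that $\Omega^1_{R_n/\bar\OO} = R_n \otimes \Omega^1_{R_0/\bar\OO}$ would have image in $E_n\,dt$ bounded independently of $n$. But this image contains $a_n^*\omega = p^{-n}\iota^*\omega$ for every $\omega \in W$, a contradiction.

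Let $\gamma$ be a nontrivial element of inertia, extended to an isometry of $\bar K$. A pro-$p$ inertia group is wild, so $|\gamma f - f| < |f|$ for all nonzero $f$ in the completion $H$ of $E_n$. We use the uniformization $A_{F'}^{\an} = G^{\an}/\Lambda$ of \cite[\S1]{BL}. Here $\Lambda$ is a split lattice, and $G$ is the generic fiber of an extension $\mathcal G$ of an abelian scheme by a split torus $\mathbb T$. The group $G(H) = \mathbb T(H)\,\mathcal G(\OO_H)$ surjects onto $A(H)$, so we may lift $a_n$ to a product $\tau g$ of this form. Both $\gamma(\tau)\tau^{-1}$ and $\gamma(g)g^{-1}$ lie in $\mathcal G(\OO_H)$ and reduce to the identity. Their product lifts $u_n$, so $u_n \in A^+$.
\end{proof}

\begin{theorem}
\label{thm:perfectoid}
For a nonclassical absolute value, the completion $\hat K$ is a perfectoid field. In particular, $\Br(\hat K)$ has no $p$-torsion.
\end{theorem}
\begin{proof}
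By \cite[Prop.~6.6.6]{GR}, it suffices for the first claim to prove that $\Omega^1_{\bar R/R} = 0$. The second then follows, since the absolute Galois group of a perfectoid field is that of a field of characteristic $p$ \cite[Thm.~3.7]{Scholze}, and so has $p$-cohomological dimension at most one. Let $N \subset \Omega$ be the image of $\bar R \otimes_R \Omega^1_{R/\OO}$. We must show that $N = \Omega$.

Because $\bar F$ is algebraically closed, the cotangent complex of $\bar R/\bar\OO$ is concentrated in degree zero and $\Omega^1_{\bar R/\bar\OO}$ is torsion-free \cite[Thms.~6.5.8, 6.5.20]{GR}. We thus have an exact sequence
\[
0 \to \bar R \otimes_{\bar\OO} \Omega^1_{\bar\OO/\OO} \to \Omega \to \Omega^1_{\bar R/\bar\OO} \to 0,
\]
whose first term is $\Omega_{\tors} \cong \bar K/\bar R$ and whose last term embeds in the line $\Omega^1_{\bar K/\bar F}$. For nonzero $\omega \in W$, the elements $\langle a_n, \omega\rangle$ lie in $N$, and their images $p^{-n}\iota^*\omega$ generate this line as an $\bar R$-module. So $N + \Omega_{\tors} = \Omega$. Every proper $\bar R$-submodule of $\bar K/\bar R$ is killed by a power of $p$. It is therefore enough to derive a contradiction from the assumption that $p^e$ kills $N \cap \Omega_{\tors}$.

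Take $\gamma$ and $u$ as in Lemma \ref{lem:inertia}. By Lemma \ref{lem:period}, and because $d \geq 2$, there are linearly independent $\omega_1, \omega_2 \in W$ whose periods at $u$ are not both zero. Order them so that $h = \iota^*\omega_2/\iota^*\omega_1 \in K_0$ satisfies $|h| \leq 1$. The function $h$ is not constant, since $\iota^*$ is injective. The elements
\[
\delta_n = \langle a_n, \omega_2\rangle - h\langle a_n, \omega_1\rangle
\]
of $N$ map to zero in $\Omega^1_{\bar K/\bar F}$, so they are torsion and are killed by $p^e$. The automorphism $\gamma$ acts on $\Omega$ and fixes $h$, so $p^e$ also kills
\[
\gamma\delta_n - \delta_n = \langle u_n, \omega_2\rangle - h\langle u_n, \omega_1\rangle
\]
for all $n$. These elements form a point of $T_p(\bar K/\bar R)$, which is the completion of $\bar R$ and is torsion-free. Hence $c_{\omega_2}(u) = h\,c_{\omega_1}(u)$. It follows that $c_{\omega_1}(u) \neq 0$ and $h \in \bar K \cap \CC_p = \bar F$, a contradiction.
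\end{proof}

\section{Brauer groups and universal norms}
\label{section:brauer}

We now pass from the residue fields of the tower to the tower itself. For an abelian group $M$, write $M\{p\}$ for its $p$-primary torsion and $M^\wedge = \varprojlim M/p^rM$. A torsion point of order prime to $p$ will be called \emph{$p'$-torsion}.

Let $Z$ be the set of closed points $z \in X$ such that $\iota(z)$ is $p'$-torsion. The curve $\iota(X)$ is not a translate of an elliptic curve, so $Z$ is finite \cite{Raynaud}. Each $z \in Z$ has a unique lift to $X_\infty$ at which all the $a_n$ are $p'$-torsion. This lift has residue field $F(z)$, and we also denote it, and its image in each $X_n$, by $z$.

\begin{lemma}
\label{lem:divisible}
Let $E/F$ be an algebraic extension whose supernatural degree is not divisible by $p^\infty$. Then every point of $X_\infty(\hat E)$ lies over a point of $Z \subset X_\infty$.
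\end{lemma}
\begin{proof}
Since $\iota$ is finite, it suffices to show that every $a \in \bigcap_n p^nA(\hat E)$ is $p'$-torsion. Enlarging $F$ inside $E$, we may assume that all finite subextensions of $E/F$ have degree prime to $p$. Let $U \subset A(\CC_p)$ be the exponential of a small ball in the Lie algebra; it is a torsion-free, Galois-stable open subgroup.

As $E$ is henselian, $A(E)$ is dense in $A(\hat E)$. Choose a finite subextension $F_1$ and $b \in A(F_1)$ with $a - b \in U$. For each $n$ there is $b_n \in A(E)$ with $p^nb_n - b \in U$. Taking the trace from $F_1(b_n)$ to $F_1$ shows that a prime-to-$p$ multiple of $b$ is divisible by $p^n$ in the finite group $A(F_1)/(U \cap A(F_1))$. So $b$ has order prime to $p$ in this group. Since $A(F_1)$ is the product of a pro-$p$ group and a finite group of order prime to $p$, we get $a \in t + U$ for a $p'$-torsion point $t$. Because $U$ is torsion-free, $t$ does not change when we shrink $U$. Thus $a = t$.
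\end{proof}

We will use Lichtenbaum's duality theorem \cite{Lichtenbaum}: for a nice curve $Y/F$, evaluation at closed points identifies $\Br(Y)\{p\}$ with the Pontryagin dual of $\Pic(Y)^\wedge$. Pullback of Brauer classes is dual to pushforward of divisors.

\begin{theorem}
\label{thm:brauer}
Evaluation at the points of $Z$ is an isomorphism
\[
\varinjlim_n \Br(X_n)\{p\} \xrightarrow{\ \sim\ } \bigoplus_{z \in Z} \Br(F(z))\{p\} = (\QQ_p/\ZZ_p)^Z.
\]
\end{theorem}
\begin{proof}
We first prove injectivity. Let $\beta \in \Br(X_m)\{p\}$ be nonzero on $X_n$ for all $n \geq m$. By duality, there are closed points $y_n \in X_n$ with $\beta(y_n) \neq 0$. Let $k^*$ be the ultraproduct of the fields $F(y_n)$ along a nonprincipal ultrafilter. The $y_n$ define a point $y \in X_\infty(k^*)$. Applying \L o\'s's theorem to a Severi--Brauer scheme representing $\beta$, we find that $\beta(y) \neq 0$.

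The bounded elements of $k^*$ form a henselian valuation ring $B \supset F$, whose residue field $k$ is complete for the absolute value given by the ultralimit. By properness, $y \in X_\infty(B)$. An Azumaya algebra over a henselian local ring splits if its reduction does, so $\beta$ is nonzero at the resulting point of $X_\infty(k)$. Let $x \in X_\infty$ be the underlying point, and let $H \subset k$ be the closure of its residue field. Then $\beta$ is nonzero in $\Br(H)$.

Either $x$ is the generic point or its residue field is algebraic over $F$. By Theorem \ref{thm:perfectoid}, in both cases $H$ embeds isometrically in $\CC_p$. By the Ax--Sen--Tate theorem, $H = \hat E$ for an algebraic extension $E/F$. We have $\Br(E)\{p\} = \Br(H)\{p\} \neq 0$, so local class field theory shows that $p^\infty$ does not divide $[E : F]$. Lemma \ref{lem:divisible} gives $x \in Z$, and $\beta(x) \neq 0$ as required.

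For surjectivity, fix $z \in Z$ and $\beta \in \Br(F(z))[p^r] = H^2(F(z), \mu_{p^r})$. In the Berkovich space $X^{\an}$, the point $z$ has a neighborhood $U$ that is an open disk over $F(z)$ and contains no other point of $Z$. View $\beta$ as a class on $U$. Let $D \subset U$ be a closed disk around $z$, with boundary point $\eta$. A compatible sequence of points $\eta_n \in X_n^{\an}$ over $\eta$ defines a nonclassical absolute value on $K$. The union of the completed residue fields $\mathcal H(\eta_n)$ is henselian with completion $\hat K$, so by Theorem \ref{thm:perfectoid}, $\beta$ dies in some $\mathcal H(\eta_n)$. The fibers over $\eta$ are finite. By K\"onig's lemma, there is therefore one $n$ for which $\beta$ dies at every point over $\eta$.

Let $\pi\colon X_n^{\an} \to X^{\an}$ be the projection. By the description of stalks in \cite[Prop.~4.2.4]{Berkovich}, the class $\beta$ vanishes in $H^2(V, \mu_{p^r})$ for some open neighborhood $V \subset \pi^{-1}(U)$ of the finite set $\pi^{-1}(\eta)$. The open sets
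\[
U_1 = \pi^{-1}(D) \cup V, \qquad U_2 = (X_n^{\an} \setminus \pi^{-1}(D)) \cup V
\]
cover $X_n^{\an}$ and intersect in $V$. The Mayer--Vietoris sequence gives a class in $H^2(X_n^{\an}, \mu_{p^r})$ that restricts to $\beta$ on $U_1$ and to zero on $U_2$. Since $X_n$ is proper, this group is $H^2(X_n, \mu_{p^r})$ \cite[Thm.~7.1.1]{Berkovich}. The image of our class in $\Br(X_n)$ has value $\beta$ at $z$ and zero at the other points of $Z$.
\end{proof}

For a nice curve $Y/F$, let $P(Y) = \Pic_{Y/F}(F)^\wedge$, where $\Pic_{Y/F}$ is the Picard scheme. The degree map $P(Y) \to \ZZ_p$ has kernel $\Jac(Y)(F)^\wedge$. Inverse limits below are taken with respect to pushforward, which preserves degrees.

\begin{theorem}
\label{thm:norms}
The natural maps
\[
\bigoplus_{z \in Z} \ZZ_p \cdot z \longrightarrow \varprojlim_n \Pic(X_n)^\wedge \longrightarrow \varprojlim_n P(X_n)
\]
are isomorphisms. In particular, $\varprojlim_n \Jac(X_n)(F)^\wedge$ is the group of $\ZZ_p$-linear zero-cycles of degree zero on $Z$, and is free of rank $\max(\#Z - 1, 0)$.
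\end{theorem}
\begin{proof}
The first map is dual to that of Theorem \ref{thm:brauer}. For the second, recall that $\Pic(X_n) \to \Pic_{X_n/F}(F)$ is injective, with cokernel $C_n = \ker(\Br(F) \to \Br(X_n))$. The group $C_n$ is killed by the degree of any divisor on $X_n$. Let $L$ be a symmetric ample line bundle on $A$. Since $[p^n]^*L \cong L^{\otimes p^{2n}}$, we have
\[
\deg a_n^*L = p^{(2d-2)n} \deg \iota^*L.
\]
On the other hand, the norm raises constants to the degree of the cover, so $C_n \to C_m$ is multiplication by $p^{2d(n-m)}$ in $\Br(F)$. It therefore kills $C_n\{p\}$ once $n$ is large in terms of $m$. Now take the inverse limit of the exact sequences $0 \to \Pic(X_n)^\wedge \to P(X_n) \to C_n\{p\} \to 0$.
\end{proof}

\begin{remark}
\label{remark:index}
By compactness, the intersection of the subgroups $\deg \Pic(X_n)^\wedge$ of $\ZZ_p$ is generated by the degrees of the points of $Z$. Thus the $p$-adic valuation of the index of $X_n$ is eventually $\min_{z \in Z} v_p(\deg z)$ if $Z$ is nonempty, and tends to infinity otherwise.
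\end{remark}

\section{De Rham sections and divisor classes}
\label{section:sections}

Let $\Delta$ be the maximal pro-$p$ quotient of $\pi_1(X_{\bar F})$, and let $\Delta = \Delta^{(0)} \supset \Delta^{(1)} \supset \cdots$ be its closed derived series. The corresponding quotients of $\pi_1(X)$ are extensions
\[
1 \to \Delta/\Delta^{(m)} \to \Pi_m(X) \to G_F \to 1.
\]
Let $\Sec_m(X)$ be the set of continuous sections of $\Pi_m(X) \to G_F$ modulo conjugation by $\Delta$. A point $x \in X(F)$ defines an element $s_x$ of each $\Sec_m(X)$.

A \emph{neighborhood} of a section of $\Pi_m(X)$ is the \'etale cover $Y \to X$ given by an open subgroup containing its image. It is a nice curve, and its geometric pro-$p$ fundamental group $\Delta_Y$ is an open subgroup of $\Delta$ containing $\Delta^{(m)}$. Since $\Delta_Y^{(j)} \supset \Delta^{(m+j)}$, any lift $s$ of the section to $\Pi_{m+j}(X)$ induces an element $s|_Y \in \Sec_j(Y)$.

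\begin{definition}
\label{def:de-rham}
Let $Y/F$ be a nice curve and $T = T_p\Jac(Y)$. An element $t \in \Sec_1(Y)$ is \emph{de Rham} if, for some finite extension $F'/F$ and some $y \in Y(F')$, the difference $t - s_y \in H^1(F', T)$ defines a de Rham extension of $\QQ_p$ by $T \otimes \QQ_p$. For $m \geq 2$, a section $s$ of $\Pi_m(X)$ is \emph{de Rham} if $s|_Y \in \Sec_1(Y)$ is de Rham for every neighborhood $Y$ of its image in $\Pi_{m-1}(X)$.
\end{definition}

By Bloch and Kato \cite[Ex.~3.11]{BK}, a class in $H^1(F', T)$ defines a de Rham extension if and only if it lies in the image of the injective Kummer map $\Jac(Y)(F')^\wedge \to H^1(F', T)$. This map sends $[y'] - [y]$ to $s_{y'} - s_y$. So the definition does not depend on $F'$ or $y$, and the sections $s_x$ are de Rham.

\begin{proposition}
\label{prop:abelian}
There is a bijection $\kappa$ from the elements of degree one in $P(Y)$ to the de Rham elements of $\Sec_1(Y)$. It sends $[y]$ to $s_y$, and it is compatible with finite extensions of $F$ and with pushforward along finite morphisms.
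\end{proposition}
\begin{proof}
Let $F'/F$ be a finite Galois extension with group $\Gamma$ such that there is a point $y \in Y(F')$. Over $F'$, define $\kappa(D)$ to be $s_y$ plus the Kummer class of $D - [y]$. By the preceding paragraph, this is a bijection onto the de Rham elements and is independent of $y$. Hence it is $\Gamma$-equivariant and has the stated compatibilities. It remains to take $\Gamma$-invariants on both sides.

We have $P(Y_{F'})^\Gamma = P(Y)$. This follows by comparing the cohomology sequences of the degree map before and after completion, since $\Jac(Y)(F')$ is the product of its $p$-adic completion and a finite group of order prime to $p$.

We also have $\Sec_1(Y_{F'})^\Gamma = \Sec_1(Y)$. Indeed, let $t$ be a section over $F'$ whose class is invariant. The normalizer of its image in $\Pi_1(Y)$ surjects onto $G_F$, and meets $T$ in $T^{G_{F'}} = 0$. So it is the image of the unique extension of $t$ to $G_F$.
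\end{proof}

Given a section $t$ of $\Pi_1(X)$, let $X_n^t$ be the neighborhood defined by the subgroup $p^n\Delta^{\ab} \cdot t(G_F)$. These are cofinal among the neighborhoods of $t$.

\begin{proposition}
\label{prop:lifts}
The map $s \mapsto (s|_{X_n^t})_n$ identifies the fiber of $\Sec_2(X) \to \Sec_1(X)$ over the class of $t$ with $\varprojlim_n \Sec_1(X_n^t)$. The de Rham elements of this fiber correspond to the elements of degree one in $\varprojlim_n P(X_n^t)$.
\end{proposition}
\begin{proof}
Let $M = \Delta^{(1)}/\Delta^{(2)}$, and let $\mathcal E \subset \Pi_2(X)$ be the preimage of $t(G_F)$, an extension of $G_F$ by $M$. Since $(\Delta^{\ab})^{G_F} = 0$, two lifts of $t$ that are conjugate under $\Delta$ are conjugate under $M$. So the fiber is the set of $M$-conjugacy classes of sections of $\mathcal E$.

Let $\Delta_n \subset \Delta$ be the preimage of $p^n\Delta^{\ab}$. Then $\bigcap_n \Delta_n = \Delta^{(1)}$, hence $\bigcap_n \Delta_n^{(1)} = \Delta^{(2)}$, and therefore $\mathcal E = \varprojlim_n \Pi_1(X_n^t)$. The sections of $\Pi_1(X_n^t)$ in a given conjugacy class form a nonempty compact set, as do the elements of $\Delta_n^{\ab}$ conjugating one of them to another. Inverse limits of nonempty compact sets are nonempty, which gives both surjectivity and injectivity. The last assertion follows from Proposition \ref{prop:abelian} and cofinality.
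\end{proof}

\section{Results}
\label{section:results}

By a \emph{$\ZZ_p$-cycle} on $X$ we mean a finite sum $\sum c_x x$ over closed points, with $c_x \in \ZZ_p$. Its degree is $\sum c_x \deg x$. It is \emph{supported on a $p'$-packet} if all the geometric points of its support lie in one $p'$-packet.

\begin{theorem}
\label{thm:metabelian}
Let $X$ be a nice curve of genus at least two over a finite extension of $\QQ_p$. There is a natural bijection between the de Rham elements of $\Sec_2(X)$ and the $\ZZ_p$-cycles of degree one on $X$ that are supported on a $p'$-packet. For $x \in X(F)$, it takes $s_x$ to $x$. If $s$ corresponds to $\xi$, then the image of $s$ in $\Sec_1(X)$ is $\kappa([\xi])$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:abelian}, each de Rham element of $\Sec_2(X)$ lies over $\kappa(D)$ for a unique $D \in P(X)$ of degree one. Fix such a $D$, and let $t$ represent $\kappa(D)$.

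The existence of $D$ shows that $\Pic_{X/F}(F)$ has an element of degree $m$ prime to $p$. Since $J(F) \to J(F)^\wedge$ is surjective, we can choose such an element $D'$ with image $mD$ in $P(X)$. Define
\[
\iota\colon X \to J, \qquad x \mapsto m[x] - D'.
\]
The induced map $\Delta^{\ab} \to T_pJ$ is multiplication by $m$, so $\iota$ identifies $\Pi_1(X)$ with the geometrically pro-$p$ fundamental group $T_pJ \rtimes G_F$ of $J$. It takes $\kappa(D)$ to the Kummer class of $mD - D' = 0$. Hence $(X_n^t)_n$ is the tower of section \ref{section:perfectoid} for $(A, \iota) = (J, \iota)$.

For any finite extension $F'/F$, the kernel of $J(F') \to J(F')^\wedge$ is the $p'$-torsion. So the set $Z$ for this tower is
\begin{equation}
\label{eqn:Z}
Z_D = \{\text{closed points } x \in X : [x] = D \text{ in } P(X_{F(x)})\},
\end{equation}
where $x$ is regarded as an $F(x)$-rational point. By Proposition \ref{prop:lifts} and Theorem \ref{thm:norms}, the de Rham elements of $\Sec_2(X)$ over $\kappa(D)$ correspond to the $\ZZ_p$-cycles of degree one on $Z_D$.

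By \eqref{eqn:Z}, any such cycle is supported on a $p'$-packet and has class $D$. Conversely, if a cycle $\xi$ of degree one is supported on a $p'$-packet, then over a splitting field all points of its support have class $[\xi]$, so $\xi$ is a cycle on $Z_{[\xi]}$. Letting $D$ vary gives the bijection. Finally, if $x \in X(F)$, then $s_x$ is induced by an $F$-point of the tower above $x$. By Lemma \ref{lem:divisible}, this point is the distinguished lift of $x \in Z_{[x]}$, so $s_x$ corresponds to $x$.
\end{proof}

\begin{corollary}
\label{cor:finite}
The map $X(F) \to \Sec_2(X)$ is injective. There is a finite set of closed points of $X$ that supports the cycles of all de Rham sections outside its image.
\end{corollary}
\begin{proof}
Injectivity is immediate. A de Rham section outside the image corresponds to a cycle on a Galois-stable $p'$-packet with at least two elements. By Baker and Poonen \cite{BP}, a curve of genus at least two has only finitely many torsion packets with more than two elements. A Galois-stable $p'$-packet $\{x, y\}$ is defined over the compositum $F_2$ of the quadratic extensions of $F$. There are finitely many of these as well, since $J(F_2)_{\tors}$ is finite and $(x, y) \mapsto [x] - [y]$ has finite fibers away from the diagonal.
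\end{proof}

One further solvable step removes all the cycles that are not points.

\begin{theorem}
\label{thm:three-step}
The map $x \mapsto s_x$ is a bijection from $X(F)$ onto the set of elements of $\Sec_2(X)$ that lift to de Rham elements of $\Sec_3(X)$. In particular, $X(F)$ is nonempty if and only if $\Pi_3(X)$ has a de Rham section.
\end{theorem}
\begin{proof}
Only surjectivity remains to be shown. Let $s$ be a de Rham section of $\Pi_3(X)$, let $t$ be its image in $\Pi_1(X)$, and write $X_n = X_n^t$. The image $\bar s$ of $s$ in $\Sec_2(X)$ is de Rham. As in the proof of Theorem \ref{thm:metabelian}, it corresponds to a cycle $\xi$ on the finite set $Z \subset X_\infty$, whose class $\xi_n \in P(X_n)$ satisfies $\kappa(\xi_n) = \bar s|_{X_n}$.

The section $s|_{X_n} \in \Sec_2(X_n)$ is de Rham, because every neighborhood of its image in $\Pi_1(X_n)$ is a neighborhood of $\bar s$. Let $Q_n$ be the set of $y \in X_n(\bar F)$ such that $[y] = \xi_n$ in $P((X_n)_{F(y)})$. Apply Theorem \ref{thm:metabelian} and \eqref{eqn:Z} to the curve $X_n$. We find that $Q_n$ is a finite Galois-stable set supporting a $\ZZ_p$-cycle of degree one, so it contains a Galois orbit of size prime to $p$.

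Let $S$ be a Sylow pro-$p$ subgroup of $G_F$. The sets of fixed points $Q_n^S$ are thus finite and nonempty, and they form an inverse system because $\xi_{n+1}$ pushes forward to $\xi_n$. Choose $y \in \varprojlim Q_n^S$. It is a point of $X_\infty$ over $\bar F^S$, a field of degree prime to $p$, so it lies over $Z$ by Lemma \ref{lem:divisible}.

Let $F'/F$ be a finite Galois extension splitting $Z$. Over $F'$, the cycles $y$ and $\xi$ on $Z$ have the same image in every $P((X_n)_{F'})$. By Theorem \ref{thm:norms} over $F'$, they are equal. Since $\xi$ is Galois-invariant, $y$ is $F$-rational, and $\bar s$ is the section of its image in $X(F)$.
\end{proof}

\section{Examples}
\label{section:examples}

We end with examples showing that the exceptional cycles in Theorem \ref{thm:metabelian} do occur, and that the universal norms depend on the twist of the tower.

\begin{example}[Two steps do not detect points]
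Let $p$ be odd, and let $f_1, f_2, f_3 \in \ZZ_p[x]$ be monic quadratics whose reductions are irreducible and distinct. Consider the genus $2$ curve
\[
X\colon y^2 = p\,f_1(x)f_2(x)f_3(x)
\]
over $\QQ_p$. The right side has odd valuation for every $x \in \QQ_p$, and its leading coefficient is not a square, so $X(\QQ_p) = \emptyset$. The Weierstrass points differ by $2$-torsion, so they lie in one $p'$-packet. They form three closed points $w_1, w_2, w_3$ of degree two. By Theorem \ref{thm:metabelian}, the cycles
\[
c_1w_1 + c_2w_2 + c_3w_3, \qquad c_i \in \ZZ_p, \quad c_1 + c_2 + c_3 = 1/2,
\]
give uncountably many de Rham elements of $\Sec_2(X)$. By Theorem \ref{thm:three-step}, there are none in $\Sec_3(X)$.
\end{example}

\begin{example}[Nonzero universal norms]
Let $p$ be odd, and let $X$ be a hyperelliptic curve of genus $g$ with all Weierstrass points rational, embedded in $J$ using one of them. Then $Z$ contains all $2g + 2$ of these points. Their differences vanish in $J(F)^\wedge$. Nevertheless, by Theorem \ref{thm:norms}, the differences of their distinguished lifts generate a submodule of rank $2g + 1$ in $J_n(F)^\wedge$ for all large $n$.
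\end{example}

\begin{example}[No universal norms]
Let $X$ have a rational point, use it to embed $X$ in $J$, and put $\iota(x) = x - a$ with $a \in J(F)$. The set $Z$ is empty unless $a$ lies on one of the countably many translates of $X$ by a $p'$-torsion point. So for $a$ outside a subset of $J(F)$ of Haar measure zero, $\varprojlim J_n(F)^\wedge = 0$, and every $p$-primary Brauer class on every $X_n$ dies further up the tower. By Remark \ref{remark:index}, the indices of the curves $X_n$ are then divisible by arbitrarily large powers of $p$.
\end{example}

\end{document}
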